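\documentclass[oneside,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The Painlev\'e-II junction and Young's law]{The Painlev\'e-II junction and Young's law for domain walls in illuminated nematic liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the energy minimizing entire solutions of the forced Painlev\'e-II equation $\Delta y=2y^3-x_1y+\alpha$ in two and three dimensions, for every $\alpha$. Apart from the Hastings--McLeod solutions there is exactly one, up to symmetries, if $|\alpha|<\frac12$, and none otherwise. It is a junction whose nodal set makes the asymptotic angle $\arccos(2\alpha)$ with $\{x_1=0\}$. This determines all the profiles that occur at the edge of the illuminated region in the scalar model of light-matter interaction in nematic liquid crystals, and shows that domain walls meet the edge according to Young's law.
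\end{abstract}
\maketitle

\section{Introduction}

When a thin nematic film is illuminated unevenly near the Fr\'eedericksz threshold, the tilt of its molecules is modelled in \cite{CDKSV,CKS1} by
\begin{equation}\label{eqModel}
\e^2\Delta v+\mu(x)v-v^3+\e af(x)=0 .
\end{equation}
Here $x$ varies in an open subset of $\R^N$, $\e>0$ is small and $a\ge0$ is fixed. We assume only that $f$ is continuous, that $\mu\in C^1$, and that $\nabla\mu\ne0$ on the edge $S=\{\mu=0\}$ of the illuminated region $\{\mu>0\}$. A solution of this or a similar equation is called \emph{minimal} if no compactly supported perturbation lowers its energy. In the illuminated region minimal solutions approach the two phases $\pm\sqrt\mu$, which merge on $S$. For global minimizers with symmetric data the following is known.
\begin{itemize}
\item If $N=1$, the phases are separated by a standard kink when $a$ is large. When $a$ is small the kink retreats to $S$ and becomes a \emph{shadow kink} \cite{CDKSV}. Sourdis \cite{Sourdis} identified its profile as a sign-changing solution of the second Painlev\'e equation.
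\item If $N=2$, which is the physical case, a domain wall crosses the illuminated disc when $a$ is large. When $a$ is small there is a \emph{shadow domain wall} along $S$ \cite{CKS1}.
\end{itemize}

To see the structure of minimal solutions $v_\e$ near $\xi\in S$, put $b=|\nabla\mu(\xi)|$ and use coordinates $x=(t,x')\in\R\times\R^{N-1}$ with the $t$-axis along $\nabla\mu(\xi)$. For centres $\xi_\e\in S$ with $\xi_\e\to\xi$, the functions
\begin{equation}\label{eqProfile}
y_\e(x)=2^{-\frac12}(b\e)^{-\frac13}v_\e\big(\xi_\e+b^{-\frac13}\e^{\frac23}x\big)
\end{equation}
are precompact in $C^1_{loc}$. We call their limits \emph{profiles at $\xi$}. Each profile is a minimal solution of
\begin{equation}\label{eqP}
\Delta y=2y^3-ty+\alpha\quad\text{in }\R^N,
\end{equation}
with energy density $\frac12|\nabla y|^2+\frac12(y^2-\frac t2)^2+\alpha y$, where
\[
\alpha=\alpha(\xi)=-\frac{af(\xi)}{\sqrt2\,|\nabla\mu(\xi)|}.
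\]

For $N=1$, (\ref{eqP}) is the Painlev\'e-II equation in the variable $-t$. If $\alpha<\frac12$, it has a Hastings--McLeod solution $Y_+$, smooth on the whole line, with $Y_+\sim\sqrt{t/2}$ as $t\to+\infty$; see \cite{HM} for $\alpha=0$ and \cite{CKV} in general. This solution changes sign if $\alpha>0$. The symmetry $(y,\alpha)\mapsto(-y,-\alpha)$ gives a solution $Y_-\sim-\sqrt{t/2}$ for $\alpha>-\frac12$.

The local structure of the defects thus depends on which minimal solutions (\ref{eqP}) has when $N\geq2$. Clerc, Kowalczyk and Smyrnelis \cite{CKS1} asked whether the forced model produces a minimal solution of a new kind. For $\alpha=0$ they constructed in \cite{CKS2} an odd planar solution that connects $Y_-$ to $Y_+$, and asked for a classification in the spirit of De Giorgi's conjecture. The description of the shadow domain wall is also proposed in \cite{Sourdis}. We answer these questions in dimensions two and three, for every value of the forcing.

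\begin{thm}\label{thm1}
For $|\alpha|<\frac12$ define $\vartheta\in(0,\pi)$ by
\begin{equation}\label{eqYoung}
\cos\vartheta=2\alpha .
\end{equation}
\begin{itemize}
\item[(i)] If $|\alpha|<\frac12$, equation (\ref{eqP}) has a minimal solution $U(t,z)$ in $\R^2$ such that $U_z>0$ and $U(t,z)\to Y_\pm(t)$ as $z\to\pm\infty$. For large $t$ its zero set is a curve
\[
z=-t\cot\vartheta+O(t^{-\frac14}).
\]
\item[(ii)] If $|\alpha|<\frac12$ and $N\in\{2,3\}$, the minimal solutions of (\ref{eqP}) are exactly
\[
Y_+(t),\qquad Y_-(t),\qquad U(t,\omega\cdot x'-c)\quad(|\omega|=1,\ c\in\R).
\]
\item[(iii)] In every dimension, the only entire solution of (\ref{eqP}) is $Y_-$ if $\alpha\ge\frac12$, and $Y_+$ if $\alpha\le-\frac12$.
\end{itemize}
\end{thm}

No growth, symmetry or monotonicity is assumed. We call $U$ the \emph{junction}. Seen from far away, its positive phase fills the \emph{wedge}
\[
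W_\omega=\{t>0,\ h_\omega>0\},\qquad h_\omega(x)=\omega\cdot x'+t\cot\vartheta .
\]

We now return to minimal solutions $v_\e$ of (\ref{eqModel}). After passing to a subsequence, there is an open set $E\subset\{\mu>0\}$ such that $v_\e\to\sqrt\mu$ in $E$ and $v_\e\to-\sqrt\mu$ in $\{\mu>0\}\setminus\overline E$ (Lemma \ref{lemGamma}). The visible wall is $\Sigma=\partial E\cap\{\mu>0\}$.

\begin{cor}\label{cor1}
Let $N\in\{2,3\}$, $\xi\in S$ and $\alpha=\alpha(\xi)$.
\begin{itemize}
\item[(i)] If $|\alpha|\ge\frac12$, the only profile at $\xi$ is the solution in Theorem \ref{thm1}(iii). If $|\alpha|>\frac12$, then $\xi\notin\overline\Sigma$.
\item[(ii)] If $|\alpha|<\frac12$ and $\xi\notin\overline\Sigma$, the only profile at $\xi$ is $Y_+$ when $\xi\in\overline E$, and $Y_-$ otherwise.
\item[(iii)] If $|\alpha|<\frac12$ and $\xi\in\overline\Sigma$, every limit of $(E-\xi)/r$ as $r\to0$ is a wedge $W_\omega$. Thus the wall meets $S$ at the angle (\ref{eqYoung}), measured in the negative phase. Along a subsequence there are centres $\xi_\e\to\xi$ whose profile is a junction. If $N=2$, all centres $\xi'_\e\to\xi$ with $\e^{-2/3}|\xi'_\e-\xi_\e|\to\infty$ give the profile $Y_+$ or $Y_-$.
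\end{itemize}
\end{cor}

Part (ii) contains the profile of the shadow domain wall. Parts (i) and (iii) say that $S$ acts like the wall of a container in capillarity, with a wetting transition at $|\alpha|=\frac12$, although the model has no boundary there and no boundary energy. For the data $f=-\frac12\partial_1\mu$ of \cite{CKS1}, with $\mu$ radial, the condition $\max_S|\alpha|<\frac12$ reads $a<\sqrt2$. This is exactly the threshold found there for the shadow domain wall.

Theorem \ref{thm1} is the counterpart for (\ref{eqP}) of Savin's theorem \cite{Savin} on the Allen--Cahn equation, with $U$ in place of the hyperbolic tangent. Two features separate it from that theorem and from \cite{CKS2}. First, for $\alpha\ne0$ no symmetry locates the nodal line of $U$. Second, the limiting interface problem has a weight that vanishes on $\{t=0\}$, together with a volume term of the same homogeneity. Perimeters with such weights were studied by Gasparetto, Paiano and Velichkov \cite{GPV}. There the volume term is absent and the contact is orthogonal. We do not determine the largest dimension in which Theorem \ref{thm1}(ii) holds. As $|\alpha|\to\frac12$, the interface problem formally becomes the Alt--Phillips problem in $\R^{N-1}$ with exponent $\frac67$, whereas the classification of cones in $\R^3$ in \cite{FR} covers exponents up to $\frac23$. However, the dimension enters only through the cones: in every dimension, a minimal solution with a wedge as a blow-down is a junction (Theorem \ref{thm2}).

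The proof starts with an explicit calibration for $Y_\pm$, whose existence in the sign-changing case was raised in \cite{Sourdis}. It is built from the quantity that appears in the classical B\"acklund transformations. We then classify the minimizing cones of the interface problem. The main step is an improvement of flatness up to $\{t=0\}$. Its viscosity framework, and the idea of touching the nodal set with smooth surfaces, are Savin's \cite{Savin}. We replace his Harnack inequality by a blow-up argument in the manner of Simon \cite{Simon}. Our barriers use a two-sided form of the division trick of Lassoued and Mironescu \cite{LM}, which was brought to this model in \cite{Sourdis}. Uniqueness follows from the sliding method \cite{BN}.

Section \ref{secProof} proves Theorem \ref{thm1}, and ends with a formal explanation of the angle in Remark \ref{remFormal}. Section \ref{secCor} proves Corollary \ref{cor1}.

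\section{Proof of the main results}\label{secProof}

We write $\HH=\{t>0\}$ and $m(t)=\sqrt{t/2}$. Unless stated otherwise, constants $C$ and $c$ in estimates depend only on $N$ and $\alpha$. By the symmetry $(y,\alpha)\mapsto(-y,-\alpha)$, every statement about the positive phase has a version for the negative phase, which we use freely. Most of the work goes into the following result.

\begin{thm}\label{thm2}
Let $N\ge2$ and $|\alpha|<\frac12$. Let $y$ be a minimal solution of (\ref{eqP}) such that $R_k^{-1/2}y(R_kx)\to m(t)\operatorname{sgn}h_{\omega_0}(x)$ in $L^1_{loc}(\HH)$, for some $R_k\to\infty$ and some unit vector $\omega_0$. Then there are a unit vector $\omega$ and numbers $c$, $T$, $C_*$ such that
\begin{equation}\label{eqTrap}
\pm y\ge0\quad\text{where}\quad t\ge T\ \text{ and }\ \pm(h_\omega-c)\ge C_*t^{-\frac14}.
\end{equation}
Given $\omega$ and $c$, at most one minimal solution satisfies (\ref{eqTrap}) for some $T$ and $C_*$.
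\end{thm}

\subsection{The one-dimensional solutions}

Any solution of (\ref{eqP}) satisfies
\begin{equation}\label{eqKO}
|y|\le\sqrt{t^+/2}+C,\qquad|\nabla y|\le C(1+|t|)
\end{equation}
at distance at least $2$ from the boundary of its domain. Indeed, in a unit ball centred at height $t_0$, the function $\big(y-\sqrt{(t_0+1)^+/2}-|\alpha|^{1/3}\big)^+$ is a subsolution of $\Delta u=2u^3$. The Keller--Osserman bound and interior estimates give (\ref{eqKO}). The same argument bounds the functions (\ref{eqProfile}) locally.

The difference $D=y_1-y_2$ of two solutions satisfies
\begin{equation}\label{eqDiff}
\Delta D=VD,\qquad V=2(y_1^2+y_1y_2+y_2^2)-t\ge-t .
\end{equation}
For entire solutions, the maximum principle shows that $D$ and $\nabla D$ decay exponentially as $t\to-\infty$, uniformly in $x'$. The same holds as $t\to+\infty$ if both $y_i/m\to1$ uniformly, because then $V\ge t$ for large $t$.

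\begin{lem}\label{lemCal}
Let $\alpha<\frac12$, and let $Y(t)$ be an entire solution with $Y/m\to1$ as $t\to+\infty$. Then $Y=Y_+$, and
\begin{equation}\label{eqExp}
Y=m-\frac{\alpha}{2t}+O(t^{-\frac52})\quad\text{as }t\to+\infty,
\end{equation}
where the expansion may be differentiated any number of times. Moreover $q:=Y'+Y^2-\frac t2$ is positive on $\R$. If $\varphi$ and $\varphi'$ decay exponentially, the energy of $Y+\varphi$ exceeds that of $Y$ by
\begin{equation}\label{eqCal}
J(\varphi)=\int_\R\Big\{\frac12\big(\varphi'+2Y\varphi+\varphi^2\big)^2+q\varphi^2\Big\}dt .
\end{equation}
\end{lem}

\begin{proof}
The equation has a formal solution in the powers $t^{(1-3j)/2}$, $j\geq0$, which begins as in (\ref{eqExp}). The difference between $Y$ and a long truncation solves a linear equation with potential at least $t$ and a source of arbitrarily high algebraic decay. The maximum principle gives (\ref{eqExp}) and its derivatives.

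It follows that $q=\frac{1-2\alpha}{4m}+O(t^{-2})>0$ for large $t$. The equation gives
\begin{equation}\label{eqq}
q'=2Yq+\alpha-\tfrac12 .
\end{equation}
So $q'<0$ at any zero of $q$, which is impossible at the last zero. Hence $q>0$. Using the equation for $Y$, the energy difference is
\begin{equation}\label{eqJ}
J(\varphi)=\int_\R\Big\{\frac12\varphi'^2+\frac12(2Y\varphi+\varphi^2)^2+\Big(Y^2-\frac t2\Big)\varphi^2\Big\}dt .
\end{equation}
Since $\int\varphi'(2Y\varphi+\varphi^2)=-\int Y'\varphi^2$, this is (\ref{eqCal}). Finally, if $Y\ne Y_+$, then (\ref{eqCal}) would show that each has more energy than the other.
\end{proof}

\begin{lem}\label{lemOrder}
Theorem \ref{thm1}(iii) holds. If $|\alpha|<\frac12$, every entire solution satisfies $Y_-\le y\le Y_+$. If in addition $y$ is minimal and $y/m\to1$ uniformly as $t\to+\infty$, then $y=Y_+$.
\end{lem}

\begin{proof}
In $B_R$, monotone iteration from a large constant produces a solution that lies above all entire solutions. By (\ref{eqKO}), letting $R\to\infty$ gives a largest entire solution. It is invariant under translations in $x'$, so it depends on $t$ alone. There is likewise a smallest one. If $|\alpha|<\frac12$, the largest lies between $Y_+$ and $\sqrt{t^+/2}+C$, so it is $Y_+$ by Lemma \ref{lemCal}. Similarly the smallest is $Y_-$.

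Let $\alpha\ge\frac12$, let $Y(t)$ be any entire solution, and define $q$ as before. By (\ref{eqKO}), $q>0$ near $-\infty$ and $q$ grows at most linearly. By (\ref{eqq}), $q\exp(-2\int_0^tY)$ is nondecreasing. Thus $q>0$ everywhere, and $Y\ge m/2$ cannot hold for all large $t$. For $u=Y/m$, the inequality $q>0$ reads
\[
u'>m(1-u^2)-\frac{u}{2t}.
\]
If $\limsup_{t\to\infty}u>-1$, this forces $u\ge\frac12$ for all large $t$. Therefore $u\to-1$, and $Y=Y_-$ by Lemma \ref{lemCal}. So the largest and smallest solutions coincide, which proves Theorem \ref{thm1}(iii).

For the last assertion, $\varphi=y-Y_+$ decays exponentially in $|t|$, uniformly in $x'$. A convex combination of (\ref{eqCal}) and (\ref{eqJ}), with a small weight on the latter, gives $J(\varphi)\ge c\int\{\varphi_t^2+(1+|t|)\varphi^2\}dt$. Let
\[
e(R)=\int_{|x'|<R}\Big\{J(\varphi)+\frac12\int_\R|\nabla_{x'}\varphi|^2dt\Big\}dx'=O(R^{N-1}).
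\]
Compare $y$ with $Y_++\chi(x')\varphi$, where $\chi=0$ for $|x'|\le R$ and $\chi=1$ for $|x'|\ge R+1$. This gives $e(R+1)\le C\big(e(R+1)-e(R)\big)$, with $C$ independent of $R$. Since $e$ cannot grow exponentially, it vanishes.
\end{proof}

\subsection{The sharp interface limit}

Both (\ref{eqP}) and (\ref{eqModel}), the latter with $u=v/\sqrt2$ and $g=-af/\sqrt2$, have the form
\begin{equation}\label{eqGen}
\e^2\Delta u=2u^3-\mu u+\e g .
\end{equation}
This class is preserved by the dilations
\begin{equation}\label{eqDil}
u\mapsto d^{-\frac12}u(x_0+rx),\qquad(\e,\mu,g)\mapsto\Big(\frac{\e}{r\sqrt d},\frac{\mu}{d},\frac{rg}{d}\Big).
\end{equation}
The limiting functional is
\[
F_{\mu,g}(E)=\int_{\partial E}\mu^{\frac32}\,d\mathcal H^{N-1}+3\int_Eg\mu^{\frac12}\,dx .
\]
Boundaries are taken relative to $\{\mu>0\}$, and minimizers refer to compact perturbations there. We use the standard theory of almost minimizers of the perimeter \cite{Maggi}: density estimates, compactness, and regularity when $N\le7$ or when a tangent cone is flat. Minimizers are represented by open sets. We write $F=F_{t,\alpha}$. If $\nu$ is the unit normal pointing into $E$ and $\nu_1$ is its $t$-component, the Euler--Lagrange equation of $F$ is
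\begin{equation}\label{eqEL}
\M:=\dv\nu+\frac{3}{2t}(\nu_1-2\alpha)=0 .
\end{equation}
The wedges $W_\omega$ satisfy it. For a function $G$, we write $\M G$ for the value of $\M$ on its level sets, with $\nu=\nabla G/|\nabla G|$.

\begin{lem}\label{lemGamma}
Let $u_k$ be minimal solutions of (\ref{eqGen}) on domains that exhaust an open set $O$. Suppose that $\e_k\to0$, $\mu_k\to\mu>0$ in $C^1_{loc}(O)$, and $g_k\to g$ in $C_{loc}(O)$. Along a subsequence there is a minimizer $E$ of $F_{\mu,g}$ such that $u_k\to\sqrt{\mu/2}$ in $E$ and $u_k\to-\sqrt{\mu/2}$ in $O\setminus\overline E$, locally uniformly. In particular, the zero sets converge locally to $\partial E$.
\end{lem}

\begin{proof}
The $u_k$ are locally bounded, as in (\ref{eqKO}). Their energies $\int\frac{\e_k}2|\nabla u|^2+\frac1{2\e_k}(u^2-\frac{\mu_k}2)^2+g_ku$ are locally bounded by comparison. Convergence in $L^1_{loc}$ to a minimizer of the $\Gamma$-limit, which is $\frac{\sqrt2}3F_{\mu,g}$ up to an additive constant, is the Modica--Mortola theorem with weights \cite{Modica,Bouchitte}.

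Suppose that $x_k\to x_0\in E$ while $u_k(x_k)$ stays away from $\sqrt{\mu(x_0)/2}$. Then $u_k(x_k+\e_kx)$ subconverges to a minimal solution of the Allen--Cahn equation other than the positive constant one. By the density estimate of \cite{CC}, this solution is negative on at least a fixed fraction $2c_0$ of $B_K$ for all $K\ge K_0$. We may take $c_0$ smaller than the constant in the density estimate for perimeter minimizers.

Let $r_k>K_0\e_k$ be the first radius at which $\{u_k<0\}$ fills exactly the fraction $c_0$ of $B_r(x_k)$. Then $r_k/\e_k\to\infty$, and $r_k\to0$ because $x_0\in E$. After dilation by $r_k$, the negative phases converge to a perimeter minimizer. It fills at least the fraction $c_0$ of each $B_r$ with $r<1$, and exactly that fraction of $B_1$. This contradicts the density estimate. The exterior of $E$ is treated in the same way.
\end{proof}

We call $E$ the \emph{limit set} of the sequence. Here is a first consequence. If $|\alpha|<\frac12$, $y$ is a minimal solution of (\ref{eqP}), and $y\ge0$ in $B_r(x)$ with $t\ge1$ and $r\le t/2$, then
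\begin{equation}\label{eqDecay}
0\le Y_+(t)-y(x)\le C\sqrt t\,e^{-cr\sqrt t}.
\end{equation}
Indeed, we may assume that $r\sqrt t$ is large. Lemma \ref{lemGamma}, after (\ref{eqDil}) with $d=t$, shows that $y/m$ is close to $1$ in $B_{r/2}(x)$. The maximum principle for (\ref{eqDiff}) then gives (\ref{eqDecay}). Together with Lemma \ref{lemOrder} this shows that, for minimal solutions,
\begin{equation}\label{eqLiou}
y\ge0\ \text{ in some half-space }\{t\ge T\}\quad\Longrightarrow\quad y=Y_+ .
\end{equation}

The next lemma excludes thin films of the other phase along the edge.

\begin{lem}\label{lemFilm}
Let $u_k$ be minimal solutions of (\ref{eqGen}) near $\xi$, with $\e_k\to0$, $\mu_k\to\mu$ in $C^1$ and $g_k\to g$ uniformly. Suppose that $\mu(\xi)=0$, that $|g(\xi)|<\frac12|\nabla\mu(\xi)|$, and that the limit set coincides with $\{\mu>0\}$ near $\xi$. Then there are $\rho,T>0$ such that, for large $k$,
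\[
u_k>0\quad\text{in }B_\rho(\xi)\cap\{\mu_k\ge T\e_k^{2/3}\}.
\]
Likewise, if $|\alpha|<\frac12$ and minimizers $E_k$ of $F$ converge to $\HH$ near $\xi\in\partial\HH$, then $E_k\supset B_\rho(\xi)\cap\HH$ for some $\rho>0$ and all large $k$.
\end{lem}

\begin{proof}
Choose $\rho$ so that $|g|<\frac12|\nabla\mu|$ in $B_{3\rho}(\xi)$ and the limit set is $\{\mu>0\}$ there. Let $Z_k=\{u_k\le0\}\cap\overline{B_{2\rho}(\xi)}$. If the assertion fails, then along a subsequence there are $x_k\in Z_k\cap B_\rho(\xi)$ with $\e_k^{-2/3}\mu_k(x_k)\to\infty$. By Lemma \ref{lemGamma}, $\sigma_k=\max_{Z_k}\mu_k\to0$.

Let $z_k$ maximize $\mu_k(x)-\sqrt{\sigma_k}|x-x_k|$ on $Z_k$, and put $d_k=\mu_k(z_k)$. Then $d_k\ge\mu_k(x_k)$, $|z_k-x_k|\le\sqrt{\sigma_k}$, and
\[
\mu_k(x)\le d_k+\sqrt{\sigma_k}\,|x-z_k|\quad\text{on }Z_k .
\]
Apply (\ref{eqDil}) at $z_k$ with $r=d=d_k$. The new parameter $\e_kd_k^{-3/2}$ tends to zero. After a similarity, the limit set minimizes $F_{t,\alpha'}$ for some $|\alpha'|<\frac12$, contains $\{t>1\}$, and has a boundary point on $\{t=1\}$. That point is regular, with $\nu_1=1$ and $\dv\nu\ge0$. This contradicts (\ref{eqEL}). For sets the proof is the same, with $Z_k=(\HH\setminus E_k)\cap\overline{B_{2\rho}(\xi)}$.
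\end{proof}

\subsection{Minimizers of the limit problem}

\begin{pro}\label{proCones}
Let $E$ minimize $F$ in $\HH$.
\begin{itemize}
\item[(i)] If $|\alpha|>\frac12$, then $E$ is $\emptyset$ or $\HH$.
\item[(ii)] If $|\alpha|<\frac12$ and $N\in\{2,3\}$, then $E$ is $\emptyset$, $\HH$, or a translate of a wedge $W_\omega$ along $\partial\HH$.
\end{itemize}
\end{pro}

\begin{proof}
Cutting a set along $\{t=\delta\}$ costs $O(\delta^{3/2})$ locally. Hence $E$ is minimal under all bounded perturbations. By comparison, its weighted perimeter in $B_r\cap\{t<\delta\}$ is at most $Cr^{N-1}\delta^{3/2}$ for $\delta\le r$.

(i) Let $\alpha>\frac12$, fix $\tau>0$, and put $Q=\{0<t<\tau,\ |x'|<R\}$ and $I(R)=\int_{E\cap Q}t^{1/2}$. Let $P$ be the weighted perimeter of $E$ in $Q$, and let $P_0$ be the integral of $t^{3/2}$ over the trace of $E$ on the top of $Q$. Comparison with $E\setminus Q$ gives $P+3\alpha I\le P_0+\tau I'$ for almost every $R$. The divergence theorem for $t^{3/2}e_1$ gives $P_0\le P+\frac32I$. So $(3\alpha-\frac32)I\le\tau I'$. As $I$ grows polynomially, it vanishes, and $E=\emptyset$.

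(ii) \emph{Step 1: cones.} Suppose that $E$ is a cone with vertex $0$. Taking a product with $\R$ if necessary, we assume $N=3$. Then $\partial E$ meets the open hemisphere in smooth, properly embedded curves. Let $\gamma$ be one of them, parametrized by arclength, and let $k=\dv\nu$. We have $\nu'=k\gamma'$ and $\gamma''=-\gamma-k\nu$. Together with (\ref{eqEL}) this gives
\[
k=-\frac3{2t}(\nu_1-2\alpha),\qquad\nu_1'=kt',\qquad t''=-t-k\nu_1 .
\]
Therefore $t^{3/2}(\nu_1-2\alpha)$ is constant on $\gamma$.

Suppose that the constant is not zero. Then $t$ is bounded away from zero, so $\gamma$ is a closed curve. The second variation of $F$ is
\[
\int_{\partial E}t^{\frac32}\Big\{|\nabla\phi|^2-\Big(|\nabla\nu|^2+\frac{3\nu_1(\nu_1-2\alpha)}{2t^2}\Big)\phi^2\Big\}\ge0 .
\]
Separate variables on the cone over $\gamma$, and use that $\frac9{16}$ is the sharp constant in Hardy's inequality $\int_0^\infty r^{5/2}\phi_r^2\ge\frac9{16}\int_0^\infty r^{1/2}\phi^2$. We obtain
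\[
\int_\gamma t^{\frac32}\Big\{\varphi'^2+\Big(\frac9{16}-k^2-1-\frac{t''}t\Big)\varphi^2\Big\}\ge0
\]
for all smooth $\varphi$. Take $\varphi=t^{-3/4}$. Since $\int_\gamma t''/t=\int_\gamma t'^2/t^2$, the left-hand side equals
\[
-\int_\gamma\Big\{\frac7{16}\Big(1+\frac{t'^2}{t^2}\Big)+k^2\Big\}<0,
\]
a contradiction.

Thus $\nu_1=2\alpha$ and $k=0$, so $\partial E$ is a disjoint union of half-planes $\partial W_\omega$. Two of these intersect unless their vectors $\omega$ are opposite, and opposite vectors give the same half-plane if $\alpha=0$. By symmetry, it remains to exclude $E=\{|z|<t\cot\vartheta\}$ with $\alpha>0$, where $z$ is the last coordinate.

Consider $E'=\{t>1,\ |z|<\zeta(t)\}$, where
\[
\zeta(1)=0,\qquad\zeta'=(1+j)\cot\vartheta,\qquad j(t)=\tfrac34t^{-\frac32}\mathbf 1_{(1,9)}(t).
\]
As $\int j=1$, the two sets agree for $t\ge9$. Let $\Psi(s)=\sqrt{1+s^2}-s\cos\vartheta$. Then $\Psi(\cot\vartheta)=\sin\vartheta$, $\Psi'(\cot\vartheta)=0$, and $\Psi''\le\sin^3\vartheta$ on $[\cot\vartheta,\infty)$. So $\Psi(\zeta')\le(1+\frac12j^2)\sin\vartheta$. Integrating the volume term by parts, we find that per unit length in the remaining direction
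\[
\frac{F(E')-F(E)}2=\int_1^9t^{\frac32}\Psi(\zeta')\,dt-\sin\vartheta\int_0^9t^{\frac32}dt\le\Big(\frac38-\frac25\Big)\sin\vartheta<0 .
\]
Using $E'$ over a long interval contradicts minimality. So the only minimizing cones are $\emptyset$, $\HH$ and wedges.

\emph{Step 2: general minimizers.} Place the origin at any point of $\partial\HH$, and let $\Theta(r)=r^{-N-1/2}F(E;B_r)$. Both terms of $F$ are homogeneous of degree $N+\frac12$. The first variation along radial fields therefore gives
\[
\Theta(r_2)-\Theta(r_1)=\int_{\partial E\cap(B_{r_2}\setminus B_{r_1})}t^{\frac32}\frac{(x\cdot\nu)^2}{|x|^{N+\frac52}} .
\]
By the bound at the start of the proof, $\Theta$ is bounded and no energy concentrates on $\partial\HH$ under rescaling. So the blow-ups and blow-downs of $E$ are minimizing cones.

If a blow-down is $\emptyset$ or $\HH$, then so is $E$, by Lemma \ref{lemFilm}. Otherwise it is a wedge. The same lemma then shows that $\partial\HH$ has points near which $E=\HH$, and points near which $E=\emptyset$. These form disjoint open sets, so some point of $\partial\HH$ is of neither type. By Lemma \ref{lemFilm} again, the blow-ups at that point are wedges. Hence $\Theta(0+)=\Theta(\infty)$ there, and $E$ is a cone.
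\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

In this subsection $|\alpha|<\frac12$, and $y$ denotes a minimal solution of (\ref{eqP}). We first show that the zero set of $y$ satisfies (\ref{eqEL}) in a viscosity sense, with a small error.

\begin{lem}\label{lemTouch}
For every $C_0$ there is $K=K(N,\alpha,C_0)$ with the following property. Let $x_0$ have height $t_0$, let $r\le t_0/2$, and suppose that $\Lambda:=r\sqrt{t_0}\ge K$. Let $\mathcal S\ni x_0$ be a hypersurface such that $(\mathcal S-x_0)/r$ is, in some orthonormal frame, a graph over the unit disc with $C^4$ norm at most $C_0$. Suppose that $y>0$ in the part of $B_r(x_0)$ above $\mathcal S$, and that for the upward normal
\[
\M\ge K\frac{\log\Lambda}{\Lambda r}\quad\text{on }\mathcal S\cap B_r(x_0).
\]
Then $y(x_0)>0$.
\end{lem}

\begin{proof}
Here constants may depend on $C_0$ but not on $K$. Note that $t_0^{3/2}\ge2\Lambda$ is large. Write
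\[
y=A+Bw,\qquad A=\frac{Y_++Y_-}2,\qquad B=\frac{Y_+-Y_-}2,
\]
so that $|w|\le1$. As a cubic in $y$, the expression $2y^3-ty+\alpha-A''-B''w$ vanishes at $Y_\pm$ and has no quadratic term. Its third root is therefore $-2A$, and (\ref{eqP}) becomes
\begin{equation}\label{eqw}
\Delta w+2\frac{B'}Bw_t+(1-w^2)(2B^2w+6AB)=0 .
\end{equation}
By (\ref{eqExp}), $B\sim m$, $B'/B=\frac1{2t}+O(t^{-5/2})$ and $A=-\frac\alpha{2t}+O(t^{-5/2})$.

Put $\gamma=\Lambda^{-3}$, and let $p$ solve
\[
p'=1-p^2-\gamma p,\qquad p(0)=\tfrac12 .
\]
It increases from $-1-\frac\gamma2+O(\gamma^2)$ to $1-\frac\gamma2+O(\gamma^2)$, and approaches these limits exponentially. Take $L=C_1\log\Lambda$ with $C_1$ large. Then $p(-L)<-1$. Also, by (\ref{eqDecay}), $w>\sup p$ at every point of $\overline{B_{r/2}(x_0)}$ that lies above $\mathcal S$ at distance at least $L/\sqrt{t_0}$ from it.

Let $\delta=\Lambda^{-1}\log\Lambda$, so that $L/\sqrt{t_0}=C_1\delta r$. Raise the graph $\mathcal S$ by $C_2\delta|s|^2/r$, where $s$ is its base variable, centred at $x_0$. Let $\zeta$ be the signed distance to the raised graph in the metric $B^2|dx|^2$, positive above it. Put
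\[
\mathcal D=B_{r/2}(x_0)\cap\{|\zeta|<L\}.
\]
We have $c\sqrt{t_0}\le B\le\sqrt{t_0}$ in $B_r(x_0)$. So, if $C_2$ is large, every point of $\partial\mathcal D$ satisfies
\begin{equation}\label{eqBdry}
\zeta=-L\qquad\text{or}\qquad w>\sup p .
\end{equation}

After dilation by $1/r$ and division by a constant, the metric has bounded derivatives. The level sets of $\zeta$ in $\mathcal D$ are then $C\delta$-close to $\mathcal S$ in $C^2$. Hence $\M\zeta\ge(K-C)\delta/r$ in $\mathcal D$. Since $|\nabla\zeta|=B$, for large $K$ we get
\[
X:=B^{-2}\Big(\Delta\zeta+2\frac{B'}B\zeta_t+6AB\Big)=B^{-1}\big(\M\zeta+O(t^{-\frac52})\big)\ge\Lambda^{-2}.
\]
For $w=p(\zeta-\tau)$, the left-hand side of (\ref{eqw}) equals
\[
B^2\Big\{2\gamma p^2+(X-\gamma)p'+6\gamma p\frac AB\Big\}.
\]
Here $A/B=O(\Lambda^{-1})$. The last term is dominated by the first if $|p|\ge\frac12$, and by the second if $|p|\le\frac12$. So all the functions $p(\zeta-\tau)$ are strict subsolutions in $\mathcal D$.

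For $\tau=2L$ this subsolution is below $-1\le w$. For all $\tau\ge0$ it is below $w$ on $\partial\mathcal D$, by (\ref{eqBdry}). Decreasing $\tau$ to $0$, we conclude that $w(x_0)>p(0)=\frac12$. Hence $y(x_0)>0$.
\end{proof}

From now on $x=(\bar x,z)$ and $\bar x=(t,x'')$, where $x''$ is absent if $N=2$. We rotate $\omega$ into the $z$-direction and write $h=z+t\cot\vartheta-c$.

We shall use Lemma \ref{lemTouch} twice in the following way. For a smooth function $\varphi$, let $G=h-H\varphi((\bar x-\bar x_0)/\rho)$. If $H/\rho\to0$ and $\rho/t$ stays bounded, then
\[
\M G=-\frac{H\sin\vartheta}{\rho^2}\Big\{\sin^2\vartheta\Big(\varphi_{tt}+\frac{3\rho}{2t}\varphi_t\Big)+\Delta_{x''}\varphi+o(1)\Big\}.
\]
Suppose also that
\begin{equation}\label{eqScales}
\rho\sqrt t\to\infty,\qquad\frac{H\sqrt t}{\log(\rho\sqrt t)}\to\infty .
\end{equation}
Consider a sequence of solutions that are positive above their zero sets and negative below them. Assume that, in the variables $((\bar x-\bar x_0)/\rho,h/H)$, the zero sets converge locally uniformly to the graph of a continuous function $\mathsf v$. Then $\mathsf v$ is a viscosity solution, hence a classical solution, of
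\begin{equation}\label{eqLin}
\sin^2\vartheta\Big(\mathsf v_{tt}+\Big(\lim\frac{3\rho}{2t}\Big)\mathsf v_t\Big)+\Delta_{x''}\mathsf v=0 .
\end{equation}
Indeed, suppose that a strict supersolution $\varphi$ touches $\mathsf v$ strictly from above. Then a level set of $G$ touches the zero set from above at a nearby point. This contradicts Lemma \ref{lemTouch}, with $r$ a small multiple of $\rho$. Contact from below is symmetric.

The next lemma supplies the required compactness.

\begin{lem}\label{lemHolder}
Let $\bar x_0=(t_0,x_0'')$, $r\le t_0/2$ and $t_0^{-1/4}\le\lambda\le r/2$. Suppose that in the cylinder $\{|\bar x-\bar x_0|<r,\ |h|<r\}$ we have $\pm y>0$ where $\pm h>\lambda$. Then any two zeros $a,b$ of $y$ in this cylinder with $\bar a,\bar b\in B_{r/2}(\bar x_0)$ satisfy
\[
|h(a)-h(b)|\le C\lambda\Big(\frac{|a-b|}r\Big)^{\frac16}.
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be the zero set in the cylinder. Let $d(a,b)$ be the smaller of the distances from $\bar a$ and $\bar b$ to $\partial B_r(\bar x_0)$. It suffices to bound the finite number
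\[
M=\sup_{a\ne b\in\Gamma}\frac{|h(a)-h(b)|}\lambda\Big(\frac{d(a,b)}{|a-b|}\Big)^{\frac16}.
\]
Suppose that $M\to\infty$ along a sequence of solutions and cylinders. Choose $a,b$ at which the quotient is at least $M/2$. Put $\rho=|a-b|$, $H=|h(a)-h(b)|$ and $d=d(a,b)$. As $H\le2\lambda$, we have $d/\rho\to\infty$, so $\rho/t_0\to0$. By the choice of the pair,
\begin{equation}\label{eqHol}
|h(a')-h(b')|\le4H\Big(\frac{|a'-b'|}\rho\Big)^{\frac16}\quad\text{for }a',b'\in\Gamma\text{ over }B_{d/2}(\bar a).
\end{equation}
Moreover, with $\Lambda=\rho\sqrt{t_0}$,
\[
C\Lambda\ge H\sqrt{t_0}\ge\frac M2t_0^{\frac14}\Big(\frac\rho{t_0}\Big)^{\frac16}=\frac M2\Lambda^{\frac16}.
\]
So (\ref{eqScales}) holds. Subtract a constant from $h$ to make $h(a)=0$. Along a subsequence, one of two cases occurs.

Suppose first that $H/\rho\to0$. Every line of the cylinder in the $z$-direction meets $\Gamma$. By (\ref{eqHol}) and the Arzel\`a--Ascoli argument, in the variables $((\bar x-\bar a)/\rho,h/H)$ the sets $\Gamma$ subconverge to the graph of a function $\mathsf v$ on $\R^{N-1}$. This function is globally H\"older continuous of exponent $\frac16$. It vanishes at $0$ and has modulus $1$ at some point. But it solves (\ref{eqLin}) without the first order term, which contradicts Liouville's theorem.

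Suppose next that $H/\rho$ has a positive limit. Apply (\ref{eqDil}) at $a$, with length $\rho$ and amplitude $\sqrt{t_0}$. By Lemma \ref{lemGamma}, the zero sets converge to a perimeter minimizing boundary in $\R^N$. It contains $0$ and, by (\ref{eqHol}), lies in $\{|z+t\cot\vartheta|\le C|x|^{1/6}\}$. Its tangent cone at infinity is thus the hyperplane $\{z+t\cot\vartheta=0\}$. By the monotonicity formula, it equals this hyperplane. But it also contains the limit of $(b-a)/\rho$, which is not on the hyperplane.
\end{proof}

Near $\partial\HH$ we measure flatness with surfaces that bend away before they reach a given height $T$. For $t>T$ define $\beta(t)\in(0,\vartheta)$ and $\psi_+(t)$ by
\begin{gather*}
\cos\beta=2\alpha+(1-2\alpha)\chi,\qquad\chi(t)=\operatorname{sech}\Big(\frac54\log\frac tT\Big),\\
\psi_+(t)=\int_t^\infty(\cot\beta-\cot\vartheta)\,ds .
\end{gather*}
Since $1-\chi$ has a double zero at $T$, the function $\beta$ is smooth on $[T,\infty)$ with a simple zero at $T$. Hence $\psi_+\to+\infty$ as $t\downarrow T$. Also
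\[
\chi\ge(T/t)^{\frac54},\qquad|\beta-\vartheta|+t|\beta'|\le C\chi,\qquad 0<\psi_+\le CT^{\frac54}t^{-\frac14},
\]
the last bound holding for $t\ge2T$. The level sets of $h-\psi_+$ have the normal $n=(\cos\beta,0,\sin\beta)$. They are entire Lipschitz graphs in the direction $(\cos\frac\vartheta2,0,\sin\frac\vartheta2)$. At a point of height $t_0$ they have bounded derivatives at the scale $t_0$, uniformly in $T$. Finally,
\begin{equation}\label{eqFlare}
\M(h-\psi_+)=\frac{1-2\alpha}t\Big(t\chi'+\frac32\chi\Big)\ge\frac{1-2\alpha}{4t}\chi .
\end{equation}
Let $\psi_-$ be defined in the same way with $-\alpha$ in place of $\alpha$. We say that $y$ is \emph{$\lambda$-flat in $B_R$} if, for some $\omega$ and $c$,
\begin{equation}\label{eqFlat}
\pm y>0\quad\text{in }B_R\cap\{t>T,\ \pm(h_\omega-c)>\lambda+\psi_\pm(t)\}.
\end{equation}

\begin{lem}\label{lemImprove}
There are $\sigma,\eta\in(0,1)$ and $T_0\geq1$, depending only on $N$ and $\alpha$, with the following property. If $T\ge T_0$ and (\ref{eqFlat}) holds with
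\[
\sigma^{-1}T^{\frac54}R^{-\frac14}\le\lambda\le\sigma R,\qquad|c|\le2\sigma R,
\]
then $y$ is $\frac12\eta\lambda$-flat in $B_{\eta R}$.
\end{lem}

\begin{proof}
The constants $\eta$ and $T_0$ are fixed below. Take a sequence of counterexamples with $\sigma\to0$, and rotate as above. Then $\lambda/R$, $c/R$ and $T/R$ tend to zero. Also $\lambda R^{1/4}\to\infty$, and $\psi_\pm/\lambda\to0$ on $\{t\ge\delta R\}$ for each $\delta>0$.

\emph{Step 1: the linearized problem.} By Lemma \ref{lemHolder}, in the variables $(\bar x/R,h/\lambda)$ the zero sets subconverge locally uniformly to the graph of a function $\mathsf v$ on a half-ball $\{|\bar x|<r_0,\ t>0\}$, where $r_0=r_0(\alpha)$. We have $|\mathsf v|\le1$ and, by (\ref{eqLin}),
\[
\sin^2\vartheta\Big(\mathsf v_{tt}+\frac3{2t}\mathsf v_t\Big)+\Delta_{x''}\mathsf v=0 .
\]
After stretching $t$, this is $\dv(t^{3/2}\nabla\mathsf v)=0$. A cutoff at height $\delta$ has weighted Dirichlet energy $O(\delta^{1/2})$. Caccioppoli's inequality therefore shows that the even extension of the bounded function $\mathsf v$ is a finite energy solution of $\dv(|t|^{3/2}\nabla\mathsf v)=0$ across $\{t=0\}$. Even finite energy solutions are smooth \cite[Thm. 1.1]{STV}, and their interior norms are controlled by $\sup|\mathsf v|$. So there is an affine function $\ell(x'')$, with coefficients bounded by $C$, such that
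\begin{equation}\label{eqTaylor}
|\mathsf v(\bar x)-\ell(x'')|\le C|\bar x|^2\quad\text{for }|\bar x|\le r_0/2 .
\end{equation}

\emph{Step 2: reaching the edge.} We claim that there is $C_1$, independent of the small number $\eta$, such that far enough along the sequence
\begin{equation}\label{eqClaim}
h\le\psi_++\lambda\big(\ell(x''/R)+C_1\eta^2\big)\quad\text{on }\{y\le0\}\cap B_{\eta R}\cap\{t>T\}.
\end{equation}
On $\{t\ge\delta R\}$ this follows from Step 1, for any fixed $\delta\in(0,\eta^2)$. So let $x_*\in B_{\eta R}$ have height between $T$ and $\delta R$. Define
\begin{gather*}
\varrho(x)^2=|x''-x_*''|^2+(h(x)-h(x_*))^2,\\
P=\lambda\Big\{\ell\Big(\frac{x''}R\Big)+C_1\eta^2-\frac tR+K_1\frac{\varrho^2}{R^2}\Big\},\qquad G=h-\psi_+-P,
\end{gather*}
on the set $Q=\{\varrho\le2\eta R,\ T<t\le2\delta R\}\subset B_{C\eta R}$. It suffices to show that $G<0$ on $Q\cap\{y\le0\}$.

Choose $K_1$ with $K_1\eta^2\ge3+\sup_{B_1}|\ell|$. Then $P\geq2\lambda$ where $\varrho\ge\eta R$, so (\ref{eqFlat}) gives the inequality there. Where $t\ge\delta R$ it follows from (\ref{eqTaylor}), if $C_1$ is large. Also $G\to-\infty$ as $t\downarrow T$. So if the inequality fails, $G$ attains its maximum over $Q\cap\{y\le0\}$ at a point $x_0$ with $\varrho<\eta R$ and $T<t_0<\delta R$.

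The level sets of $G$ have the normal
\[
\nu=\frac{n-\sin\beta\,\nabla P}{|n-\sin\beta\,\nabla P|},
\]
which is a smooth function of $(\beta,\nabla P)$. In $Q$ we have $|\nabla P|+R|D^2P|=O(\lambda/R)$, with a constant depending on $K_1$. Let $\Pi$ be the orthogonal projection onto $(\nabla h)^\perp$. Expanding in $\nabla P$, and using $|\beta-\vartheta|+t|\beta'|\le C\chi$, we find
\[
\begin{split}
\M G={}&\M(h-\psi_+)-\sin\vartheta\Big\{\operatorname{tr}(\Pi D^2P)+\frac3{2t}e_1\cdot\Pi\nabla P\Big\}\\
&+O\Big(\Big(\chi+\frac\lambda R\Big)\frac\lambda{Rt}\Big).
\end{split}
\]
Since $\Pi\nabla h=0$, the middle term, including its sign, equals
\[
\frac{\lambda\sin\vartheta}{Rt}\Big\{\frac32\sin^2\vartheta-2K_1(N-2)\frac tR\Big\}.
\]
This is at least $\lambda\sin^3\vartheta/(Rt)$ if $\delta$ is small. As $\lambda/R\to0$, this term and (\ref{eqFlare}) absorb the error. Hence
\[
\M G\ge\frac{1-2\alpha}8T^{\frac54}t^{-\frac94}\quad\text{in }Q .
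\]

The level set of $G$ through $x_0$ is the preimage of a level set of $h-\psi_+$ under the near-identity map $x\mapsto x-P(x)e_N$. So it satisfies the geometric hypothesis of Lemma \ref{lemTouch} with $r=c_1t_0$, where $c_1$ and $C_0$ depend only on $N$ and $\alpha$. The part of $B_r(x_0)$ above it lies in $Q\cap\{G>G(x_0)\}$, where $y>0$. The lemma asks for $\M\ge Ct_0^{-5/2}\log t_0$, and this holds if $T_0$ is large. We get $y(x_0)>0$, a contradiction. This proves (\ref{eqClaim}).

\emph{Step 3.} The symmetric estimate holds on $\{y\ge0\}$. Now
\[
h-\lambda\ell(x''/R)=\tilde\omega\cdot x'+t\cot\vartheta-\tilde c,\qquad|\tilde\omega|=1+O(\lambda^2/R^2).
\]
Normalizing $\tilde\omega$ changes this function by $o(\lambda)$ in $B_R$. So $y$ is $(C_1\eta^2+o(1))\lambda$-flat in $B_{\eta R}$. For $\eta\le1/(4C_1)$ this contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
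\emph{Step 1: proof of (\ref{eqTrap}).} Apply Lemma \ref{lemGamma} to $R_k^{-1/2}y(R_kx)$, for which $\e_k=R_k^{-3/2}$. Cover $\partial\HH\cap\overline{B_1}\cap\{|h_{\omega_0}|\ge\sigma/2\}$ by finitely many balls given by Lemma \ref{lemFilm}. We obtain one $T\ge T_0$ such that $y$ is $\frac12\sigma R_k$-flat in $B_{R_k}$ for all large $k$. Fix this $T$. Let $\lambda(R)$ be the infimum of the $\lambda>0$ for which $y$ is $\lambda$-flat in $B_R$. It is nondecreasing in $R$.

Evaluating (\ref{eqFlat}) at a fixed zero of $y$ in $\{t>T\}$ shows that $|c|\le\lambda+O(1)$ as $R\to\infty$. So the condition on $c$ in Lemma \ref{lemImprove} is automatic for large $R$. Put $a(R)=\lambda(R)/R$ and $b(R)=\sigma^{-1}(T/R)^{5/4}$. There is $R_*$, with $b(R_*)<\sigma$, such that
\[
R\ge R_*,\quad a(R)<\sigma\quad\Longrightarrow\quad a(\eta R)\le\tfrac12\max\{a(R),b(R)\}.
\]
By induction, $a(\eta^jR_k)\le\max\{2^{-j}\sigma,b(\eta^jR_k)\}$ as long as $\eta^jR_k\ge R_*$. Given $R\ge R_*$, choose $j$ with $R\le\eta^jR_k<R/\eta$, and let $k\to\infty$. This gives
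\[
\lambda(R)\le\sigma^{-1}T^{\frac54}R^{-\frac14}.
\]
As $\lambda(R)$ is nondecreasing, it vanishes identically. The parameters $(\omega,c)$ stay bounded as $R\to\infty$, and passing to a limit gives (\ref{eqTrap}), with $2T$ in place of $T$.

\emph{Step 2: a maximum principle.} Let $y_1,y_2$ be minimal solutions satisfying (\ref{eqTrap}) with the same $h$. By (\ref{eqDecay}) and (\ref{eqLiou}), each has the following properties.
\begin{itemize}
\item[(a)] For every $\tau>0$, $y_i/m\to\pm1$ as $t\to+\infty$, uniformly on $\{\pm h\ge\tau\}$.
\item[(b)] $y_i-Y_\pm\to0$ as $h\to\pm\infty$, uniformly for bounded $t$.
\end{itemize}
Fix $\tau_0>0$. For $\tau\ge\tau_0$ let $D_\tau(x)=y_1(x)-y_2(x+\tau e_N)$, which solves (\ref{eqDiff}). We claim that there is a set $Q=\{|t|\le T_1,\ |h|\le M\}$ such that, for all $\tau\geq\tau_0$,
\begin{equation}\label{eqMP}
D_\tau\le0\ \text{ in }Q\quad\Longrightarrow\quad D_\tau\le0\ \text{ in }\R^N .
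\end{equation}

The operators $L_\pm=-\partial_t^2+6Y_\pm^2-t$ have potentials tending to $+\infty$. They are positive by the quadratic part of (\ref{eqCal}). Add to $1$ a large multiple of the first eigenfunction, cut off far away. This gives $\Phi_\pm(t)\ge1$, equal to $1$ for large $|t|$, with $L_\pm\Phi_\pm\ge\frac12$.

Where $D_\tau>0$ we have $Y_-\le y_2(\cdot+\tau e_N)<y_1\le Y_+$. At such a point, either $h\le-\tau_0/2$ or $h+\tau\ge\tau_0/2$. By (a), if $t$ is large, the two values are both close to $-m$ or both close to $m$, in ratio. Thus $V\ge1$ on $\{D_\tau>0,\ |t|\ge T_1\}$ for some $T_1$. We take $T_1$ so large that $\Phi_\pm=1$ for $|t|\ge T_1-1$. By (b), for large $M$ the function $V$ is as close as we wish to $6Y_\pm^2-t$ on $\{D_\tau>0,\ |t|\le T_1,\ \pm h\ge M\}$.

Define $\Phi$ outside $Q$ to be $\Phi_\pm$ where $\pm h>M$, and $1$ where $|t|>T_1$. Then $-\Delta\Phi+V\Phi\ge\frac14$ on $\{D_\tau>0\}\setminus Q$. For small $\delta$, the function $\tilde\Phi=(1+\delta^2|x|^2)\Phi$ is a strict supersolution there, and $D_\tau/\tilde\Phi\to0$ at infinity. If $D_\tau\le0$ in $Q$, this quotient cannot have a positive maximum. This proves (\ref{eqMP}).

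\emph{Step 3: sliding.} Limits of translates in $x''$ are minimal and still satisfy (\ref{eqTrap}), so they differ from $Y_+$. The strong maximum principle gives $\sup_Q(y_1-Y_+)<0$. By (b) and (\ref{eqMP}), $D_\tau\le0$ for large $\tau$. Let $\tau_*\ge\tau_0$ be the least number such that $D_\tau\le0$ for all $\tau\ge\tau_*$.

If $\tau_*>\tau_0$, then $\sup_QD_{\tau_*}=0$, by (\ref{eqMP}) and the gradient bound (\ref{eqKO}). Translating in $x''$ and using the strong maximum principle, we obtain two minimal solutions that satisfy (\ref{eqTrap}) and $\tilde y_1=\tilde y_2(\cdot+\tau_*e_N)$. This contradicts (a) on $\{h=-\tau_*/2\}$. So $\tau_*=\tau_0$. As $\tau_0$ was arbitrary,
\begin{equation}\label{eqSlide}
y_1(x)\le y_2(x+\tau e_N)\quad\text{for all }\tau\ge0 .
\end{equation}
Exchanging $y_1$ and $y_2$ gives $y_1=y_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}
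Part (iii) was proved in Lemma \ref{lemOrder}. Let $|\alpha|<\frac12$ and $N\in\{2,3\}$, and let $y$ be minimal. By Lemma \ref{lemGamma} and Proposition \ref{proCones}, some sequence $R_k^{-1/2}y(R_kx)$ with $R_k\to\infty$ has as its limit set $\emptyset$, $\HH$ or a translated wedge. In the last case a diagonal argument gives another sequence whose limit set is the wedge itself.

If the limit set is $\HH$, Lemma \ref{lemFilm} gives $y>0$ in $B_{\rho R_k}\cap\{t\ge T\}$ for all large $k$. Then $y=Y_+$ by (\ref{eqLiou}). Likewise, the limit set $\emptyset$ gives $y=Y_-$. By Theorem \ref{thm2}, every other minimal solution satisfies (\ref{eqTrap}).

We next show that such a solution exists in the plane. Let $\chi(z)$ be smooth, equal to $0$ for $z\le-1$ and to $1$ for $z\ge1$. Minimize the energy on $\{|t|<R,\ |z|<L\}$ with the boundary values of $Y_-+\chi(Y_+-Y_-)$. Comparing the minimizer $y$ with this function gives
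\[
\sum_\pm\int_{1<\pm z<L}J_\pm\big(y(\cdot,z)-Y_\pm\big)\,dz\le C(R).
\]
Here $J_\pm\ge0$ is the functional of Lemma \ref{lemCal} for $Y_\pm$, and $C(R)$ does not depend on $L$. By (\ref{eqCal}) and (\ref{eqJ}), $J_\pm$ controls the square of the $H^1_0(-R,R)$ norm. So if $L\ge R$ is large enough, there are $z_\pm\in(-L/2,L/2)$ with $y(0,z_\pm)$ as close as we wish to $Y_\pm(0)$. Note that $Y_-(0)<Y_+(0)$ by the strong maximum principle. Hence $y(0,z_0)=\frac12(Y_+(0)+Y_-(0))$ for some $|z_0|<L/2$.

Translate $z_0$ to $0$ and let $R\to\infty$, using (\ref{eqKO}). The limit is a minimal solution $U$ in $\R^2$, different from $Y_\pm$. After a translation and a reflection in $z$, it satisfies (\ref{eqTrap}) with $\omega=1$ and $c=0$. Now (\ref{eqSlide}) with $y_1=y_2=U$ gives $U_z\ge0$, and the strong maximum principle gives $U_z>0$. Property (b) gives the limits as $z\to\pm\infty$, and (\ref{eqTrap}) locates the zero set. This proves (i).

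By Fubini's theorem, $U(t,\omega\cdot x'-c)$ is minimal in every dimension. It satisfies (\ref{eqTrap}), so by Theorem \ref{thm2} it is the only minimal solution that does. The solutions $Y_\pm$ are minimal by (\ref{eqCal}). This proves (ii).
\end{proof}

\begin{rem}\label{remFormal}
The angle and the threshold can be read formally from the energy. If $\nu$ is a constant unit vector with $\nu_1=2\alpha$, the energy density of (\ref{eqP}) equals
\[
\frac12\Big|\nabla y-\Big(\frac t2-y^2\Big)\nu\Big|^2+\dv\Big(\Big(\frac{ty}2-\frac{y^3}3\Big)\nu\Big).
\]
A transition between the phases makes the square small only if its normal is $\nu$. Such a vector exists, and is not parallel to the $t$-axis, precisely when $|\alpha|<\frac12$. In that range, however, the first order system obtained by setting the square equal to zero is incompatible. So this identity does not give a formula for $U$.
\end{rem}

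\section{Proof of Corollary \ref{cor1}}\label{secCor}

\begin{proof}
We put $u_\e=v_\e/\sqrt2$ and use (\ref{eqDil}) with $d=r$. This dilation leaves the condition $\mu\ge T\e^{2/3}$ and the profiles unchanged. If it is centred at points of $S$ tending to $\xi$, and $\e^{2/3}\ll r\ll1$, then the limit set minimizes $F_{bt,b\alpha}=b^{3/2}F$ in $\HH$.

(i) The first assertion is Theorem \ref{thm1}(iii). If points $z_j\in\Sigma$ tend to $\xi$, dilate $E$ about $z_j$ with $r=\mu(z_j)$. By compactness and the density estimates we obtain, after a translation, a minimizer of $F$ with nonempty boundary. For $|\alpha|>\frac12$ this contradicts Proposition \ref{proCones}(i).

(ii) If $\xi\in\overline E\setminus\overline\Sigma$, then $E=\{\mu>0\}$ near $\xi$. By Lemma \ref{lemFilm}, every profile at $\xi$ is nonnegative for large $t$. It equals $Y_+$ by (\ref{eqLiou}). The other case is symmetric.

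The same argument applies to a dilated sequence and gives the following fact.
\begin{itemize}
\item[($*$)] If its limit set equals $\HH$ (respectively $\emptyset$) near $p\in\partial\HH$, then all centres that converge to $p$ after the dilation give the profile $Y_+$ (respectively $Y_-$).
\end{itemize}

(iii) Let $(E-\xi)/r_j\to E_0$ with $r_j\to0$. Since $\xi\in\overline\Sigma$, there are $z_j\in\Sigma$ with $|z_j-\xi|=o(r_j)$. By Lemma \ref{lemGamma} we can choose $\e_j\ll r_j^{3/2}$ so small that two conditions hold. First, the functions $r_j^{-1/2}u_{\e_j}(\xi+r_jx)$ have the limit set $E_0$. Second, $u_{\e_j}$ has a zero within $o(r_j)$ of $\xi$ at which $\mu\ge j\e_j^{2/3}$. By Lemma \ref{lemFilm}, $E_0$ equals neither $\HH$ nor $\emptyset$ near the origin. So $E_0=W_\omega$ for some $\omega$, by Proposition \ref{proCones}(ii).

By ($*$), centres in $S$ of the form $\xi\pm r_j(0,\omega)+o(r_j)$ give the profiles $Y_\pm$. Join them by paths in $S$ that shrink to $\xi$. As $Y_-(0)<U(0,0)<Y_+(0)$, for large $j$ some centre $\xi_{\e_j}$ on the path gives $y_{\e_j}(0)=U(0,0)$ in (\ref{eqProfile}). The resulting profile differs from $Y_\pm$, so it is a junction by Theorem \ref{thm1}(ii).

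Finally, let $N=2$, and let $\xi'_\e$ be as in the statement. Dilate about $\xi_\e$ with $r=|\xi'_\e-\xi_\e|$. By Proposition \ref{proCones}(ii), the limit set equals $\HH$ or $\emptyset$ near every point of $\partial\HH$, with at most one exception. By ($*$), the origin is an exception, because the profile centred at $\xi_\e$ is a junction. The dilated points $\xi'_\e$ have distance one from the origin. So ($*$) shows that their profile is $Y_+$ or $Y_-$.
\end{proof}

\end{document}
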